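# Talagrand's inequality and Lipschitz stability for stochastic heat equations with Hölder noise coefficient

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study systems of stochastic reaction–diffusion equations driven by multiplicative space-time white noise. The noise coefficient is uniformly elliptic and Hölder continuous of an arbitrary positive exponent. We show that, after an adapted rotation of the noise, the equation has a pathwise unique strong solution. This solution is Lipschitz in the initial condition and in the coefficients, in every moment of the uniform norm. We deduce Talagrand's quadratic transportation inequality under the uniform distance and a log-Harnack inequality. Both were previously known for Lipschitz noise coefficients. The main tool is a Schauder estimate for the Kolmogorov equation that is uniform in the Galerkin dimension.

## 1. Introduction

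Let $I$ be either $[0,1]$, with Dirichlet or Neumann boundary conditions, or the circle $\mathbb R/\mathbb Z$. Fix $d\ge1$ and put $H=L^2(I;\mathbb R^d)$. Let $E$ be the space of continuous maps $I\to\mathbb R^d$, vanishing at the endpoints in the Dirichlet case. We consider

$$du=\big(\tfrac12\Delta u+b(u)\big)\,dt+\sigma(u)\,dW,\qquad u_0\in E. \tag{1.1}$$

Here $W$ is an $\mathbb R^d$-valued space-time white noise, and the Borel maps $b:\mathbb R^d\to\mathbb R^d$ and $\sigma:\mathbb R^d\to\mathbb R^{d\times d}$ act pointwise. Solutions are adapted and have continuous paths in $E$. Put $a=\sigma\sigma^{\mathsf T}$.

**Assumption (A).** For some $\beta,\kappa\in(0,1]$ and $L<\infty$, and all $y,y'\in\mathbb R^d$,

$$\kappa\le a(y)\le\kappa^{-1},\qquad |a(y)-a(y')|+|b(y)-b(y')|\le L\,\omega(|y-y'|),\qquad \omega(r):=r^\beta+r .$$

Write $\|u\|_T=\sup_{t\le T,\,x\in I}|u_t(x)|$. Let $W_p$ be the corresponding Wasserstein distance on $C([0,T];E)$, and let $\operatorname{Ent}(\nu|\mu)$ denote relative entropy.

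### Previous results

*Functional inequalities.* Talagrand's inequality $W_2^2\le C\operatorname{Ent}$ was proved for diffusions by Djellout, Guillin and Wu [DGW]. For (1.1) under the uniform distance, it is due to Khoshnevisan and Sarantsev [KS] for additive noise, and to Shang and Zhang [SZ] for bounded Lipschitz $\sigma$ and Lipschitz $b$. Wang and Zhang [WZ2] allowed random initial data. The strong Feller property [PZ] and the log-Harnack inequality [WZ1] are known for nondegenerate Lipschitz $\sigma$. I know of no proof of either inequality for (1.1) with general Hölder $\sigma$, at any exponent $\beta<1$.

*Uniqueness.* For scalar equations on $\mathbb R$, pathwise uniqueness holds for $\beta>3/4$ by Mytnik and Perkins [MP], and for $\beta=3/4$ by Li, Xiong and Yang [LXY]. The latter paper also proves Lipschitz dependence on the initial condition for the first moment of a weighted $L^1$ norm. For $\beta<3/4$, even uniqueness in law can fail if $\sigma$ vanishes [MMP].

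For elliptic $\sigma$, Han proved uniqueness in law in three settings:

- for $\beta>3/4$ [H1];
- for $\beta>2/3$ on the circle, including systems [H2];
- for every $\beta>0$, for the scalar equation on the circle [H3].

The paper [H3] leaves systems and Dirichlet or Neumann conditions open.

### New results

**Theorem A (Talagrand's inequality).** Assume (A). For each $u_0\in E$, equation (1.1) has a weak solution, unique in law. Its law $\mu$ on $C([0,T];E)$ satisfies

$$W_2(\nu,\mu)^2\le C\operatorname{Ent}(\nu|\mu)\qquad\text{for all probability measures }\nu,$$

where $C$ depends only on $T,d,\beta,\kappa,L$.

By the standard tensorization argument, all product measures $\mu^{\otimes n}$ therefore have Gaussian concentration with a constant independent of $n$.

The proofs in the Lipschitz case compare two solutions driven by the same noise. We recover such a comparison by changing the square root of the covariance.

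Let $\Lambda=\sqrt{-\Delta}$. Let $(e_i)_{i\ge1}$ be the usual trigonometric orthonormal basis of $H$, ordered so that $\Lambda e_i=\lambda_ie_i$ with $\lambda_i$ nondecreasing. Call a continuous symmetric matrix field $\alpha$ on $I$ *elliptic* if $\kappa\le\alpha\le\kappa^{-1}$. Cholesky factorization of the matrix $(\langle e_i,\alpha e_j\rangle)$ gives a unique operator $R[\alpha]$ such that

$$R[\alpha]e_i\in\operatorname{span}(e_1,\dots,e_i),\qquad \langle R[\alpha]e_i,e_i\rangle>0,\qquad \|R[\alpha]\varphi\|_2^2=\langle\varphi,\alpha\varphi\rangle .$$

This operator is invertible on $H$, and $\|R[\alpha]^{\pm1}\|\le\kappa^{-1/2}$. For a cylindrical Brownian motion $B$ on $H$, consider

$$du=\big(\tfrac12\Delta u+b(u)\big)\,dt+R[a(u)]^*\,dB. \tag{1.2}$$

All equations are understood after testing against each $e_i$, or equivalently in mild form.

Equations (1.1) and (1.2) have the same weak solutions. Indeed, $O_t=\sigma(u_t)^{\mathsf T}R[a(u_t)]^{-1}$ is an orthogonal operator on $H$. By Lévy's theorem, the relations $dB=O_t^*dW$ and $dW=O_t\,dB$ turn either equation into the other.

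**Theorem B (strong well-posedness after rotation).** Assume (A). For each $u_0\in E$, equation (1.2) has a pathwise unique strong solution $u$. Suppose $(\tilde a,\tilde b)$ also satisfies (A), and let $\tilde u$ be the corresponding solution started at $\tilde u_0\in E$ and driven by the same $B$. Then, for every $p\in[1,\infty)$,

$$\big(\mathbb E\|u-\tilde u\|_T^p\big)^{1/p}\le C\big(\|u_0-\tilde u_0\|_\infty+\|a-\tilde a\|_\infty+\|b-\tilde b\|_\infty\big),$$

where $C=C(p,T,d,\beta,\kappa,L)$. In particular, the same bound holds for the $W_p$ distance between the laws of the solutions of (1.1).

The corresponding statement for ordinary SDEs is false. For a scalar SDE with $\sigma>0$, the Cholesky factor is $\sigma$ itself, and pathwise uniqueness can fail for elliptic Hölder $\sigma$ [Ba].

**Theorem C (log-Harnack inequality, in entropy form).** Assume (A), and let $\mathcal P_t(v,\cdot)$ be the law of $u_t$ when $u_0=v$. There is $C=C(d,\beta,\kappa,L)$ such that

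$$\operatorname{Ent}\big(\mathcal P_t(v,\cdot)\,\big|\,\mathcal P_t(v',\cdot)\big)\le\frac{C\|v-v'\|_\infty^2}{t\wedge1},\qquad t>0,\quad v,v'\in E .$$

Consequently $\mathcal P_t$ is strong Feller and has at most one invariant probability measure.

Unlike [SZ], we need ellipticity. By [MMP], it cannot be dropped from the uniqueness statements. We make no claim of pathwise uniqueness for the unrotated equation (1.1).

### Method

There are two steps.

1. Because $R$ is triangular, its action on frequencies up to $k$ depends only on the frequencies of $a(u)$ up to $2k$.
2. Averaged over an interval of length $1/k$, the difference $a(u_t)-a(u'_t)$ has size about $k^{(1-\beta)/2}\|u-u'\|_T$. This bound is linear in $u-u'$. Since the stochastic convolution gains a factor $k^{-1/2}$, the estimates close for every $\beta>0$.

The idea of factoring the covariance so that only spatial averages of the covariance difference matter appears in [H3]. That paper combines a weighted Haar factor with Gaussian expansions and a Girsanov control. The linear estimate in step 2 is new. We prove it by a version of the Itô–Tanaka trick [FGP], using the Schauder estimate of Section 3.

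That Schauder estimate is inspired by finite-dimensional partial Schauder theory [DK] and by the device of splitting off a constant part of an elliptic noise [PW]. To pass from stability to Theorem A, we use the Girsanov argument of [DGW] and the reduction to low moments of [SZ].

## 2. Notation and elementary estimates

Constants in $\lesssim$ and $\asymp$ depend only on $d,\beta,\kappa,L$, on fixed decay orders, and on the moment exponent $p$ when one is present. On the circle, $|x-y|$ denotes the geodesic distance.

Let $P_t=e^{t\Delta/2}$, with scalar kernel $p_t$. Put $V_k=\operatorname{span}\{e_i:\lambda_i\le k\}$, and let $\pi_k$ be the orthogonal projection onto $V_k$.

Fix a smooth even function $m$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. For real $k\ge1$, put

$$Q_k=m(\Lambda/k),\qquad \Pi_k=m(\Lambda^\sharp/2k).$$

Here $\Lambda^\sharp$ is the Neumann version of $\Lambda$ if $I=[0,1]$, and $\Lambda^\sharp=\Lambda$ on the circle. These operators act entrywise on vector and matrix fields.

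For $0<\ell\le2$ and $n\ge2$, let $\varrho_{\ell,n}(x,y)=\ell^{-1}(1+|x-y|/\ell)^{-n}$. Then

$$\int\varrho_{\ell,n}(x,y)\,dy\lesssim1,\qquad \int\varrho_{\ell,n}(x,y)\varrho_{\ell',n}(y,z)\,dy\lesssim\varrho_{\ell\vee\ell',n}(x,z). \tag{2.1}$$

The second bound follows from the first when $|x-z|\le\ell\vee\ell'$. Otherwise, split the integral according to whether $|x-y|$ or $|y-z|$ is at least $|x-z|/2$.

For $N\ge1$ and $0\le s\le1$, let $q_s$ be the kernel of $Q_NP_s$, and put $\ell_s=(s+N^{-2})^{1/2}$. For each fixed $n$,

$$|\partial_x^jq_s(x,y)|\lesssim\ell_s^{-j}\varrho_{\ell_s,n}(x,y)\quad(j=0,1),\qquad 0\le p_s\lesssim\varrho_{\sqrt s,n}\quad(s>0). \tag{2.2}$$

To see this, note that $(N\ell_s)^{-2}+s\ell_s^{-2}=1$. Hence the symbols $\xi\mapsto m(\xi/N\ell_s)e^{-s\xi^2/2\ell_s^2}$ form a bounded set of Schwartz functions. This gives (2.2) on $\mathbb R$, and the method of images gives it on $I$.

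It follows that $Q_Nv\to v$ in $E$, uniformly for $v$ in compact subsets of $E$. It also follows that each row $\psi$ of the kernel of $Q_k$ or $\Pi_k$ satisfies

$$\|\psi\|_1\lesssim1,\qquad\|\psi\|_2\lesssim k^{1/2}. \tag{2.3}$$

Finally, $Q_k=Q_{2k}Q_k$ and $\Pi_k=\Pi_{2k}\Pi_k$, so Hölder's inequality gives

$$\|Q_kc\|_\infty\lesssim k^{1/p}\|Q_kc\|_p,\qquad\|\Pi_kc\|_\infty\lesssim k^{1/p}\|\Pi_kc\|_p. \tag{2.4}$$

**Lemma 1.** If $\alpha,\alpha'$ are elliptic, $k\ge1$ and $\varphi\in V_k$, then

$$\|(R[\alpha]-R[\alpha'])\varphi\|_2\lesssim\log(2k)\,\|\Pi_k(\alpha-\alpha')\|_\infty\|\varphi\|_2 .$$

*Proof.* Let $\alpha_t=(1-t)\alpha+t\alpha'$. Let $A_t$ and $R_t$ be the matrices of $\pi_k\alpha_t\pi_k$ and $R[\alpha_t]$ on $V_k$. Then $A_t=R_t^{\mathsf T}R_t$, and $R_t$ is upper triangular and smooth in $t$.

A product of components of two elements of $V_k$ is a combination of eigenfunctions of $\Lambda^\sharp$ with eigenvalues at most $2k$. Such a product is fixed by $\Pi_k$. Hence $\|\dot A_t\|\lesssim\|\Pi_k(\alpha-\alpha')\|_\infty$.

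The matrix $S=\dot R_tR_t^{-1}$ is upper triangular, and

$$S+S^{\mathsf T}=(R_t^{-1})^{\mathsf T}\dot A_tR_t^{-1}.$$

We apply the classical bound for triangular truncation. Let $n=\dim V_k\lesssim k$. By repeated bisection, the strictly upper part of an $n\times n$ matrix is a sum of $\lceil\log_2n\rceil$ matrices, each consisting of rectangular submatrices with disjoint rows and disjoint columns. Each summand, and also the diagonal, has norm at most that of the whole matrix. Thus

$$\|S\|\le(1+\lceil\log_2n\rceil)\|S+S^{\mathsf T}\|.$$

This gives $\|\dot R_t\|\lesssim\log(2k)\|\dot A_t\|$. Integrate over $t\in[0,1]$. ∎

## 3. A Schauder estimate uniform in the dimension

Fix $N\ge2$, and write $V=V_{2N}$, $\pi=\pi_{2N}$ and $Q=Q_N$. Let $f:\mathbb R^d\to\mathbb R$ have modulus of continuity $L\omega$.

Let $a_N,b_N,f_N$ be mollifications of $a,b,f$ at scale $1/N$. They keep the modulus $L\omega$, and $\kappa\le a_N\le\kappa^{-1}$. Their derivatives of every positive order are bounded, and they converge uniformly to $a,b,f$.

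For a smooth function $G$ on $V$, identify its derivatives with the kernels

$$\nabla G(v)(x)=\sum_i\partial_iG(v)\,e_i(x),\qquad \nabla^2G(v)(x,y)=\sum_{i,j}\partial_i\partial_jG(v)\,e_i(x)e_j(y)^{\mathsf T}.$$

Define

$$\mathcal LG(v)=\big\langle\tfrac12\Delta v+b_N(Qv),\nabla G(v)\big\rangle+\tfrac12\int_Ia_N(Qv(y)):\nabla^2G(v)(y,y)\,dy .$$

This is the generator of a diffusion on $V$ with diffusion matrix $\pi a_N(Qv)\pi\ge\kappa$.

For $z\in I$, let $G_r=G^z_r$ be the semigroup of this diffusion applied to $v\mapsto f_N(Qv(z))$. Thus $\partial_rG_r=\mathcal LG_r$. By standard differentiability of finite-dimensional stochastic flows, $G$ is smooth. Its $v$-derivatives of each positive order are bounded on $[0,1]\times V$, with bounds that a priori depend on $N$.

For $\psi\in L^2(I;\mathbb R)$ and $v\in E$, put

$$F_r(v)=\int_I\psi(z)\,G_r^z(\pi v)\,dz .$$

**Proposition 2.** The following bounds are uniform in $N$ and in $v,v'\in E$. For $0<r\le1$,

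$$\|\nabla F_r(v)\|_2\lesssim r^{\beta/4-1/2}\|\psi\|_2,\qquad\int_I|\nabla^2F_r(v)(y,y)|\,dy\lesssim r^{\beta/4-1}\|\psi\|_1. \tag{3.1}$$

For $N^{-2}\le r\le1$,

$$\|\nabla F_r(v)\|_q\lesssim r^{(\beta-1)/4}\|\psi\|_q\quad(q=1,2),\qquad\|\Lambda\nabla F_r(v)\|_2\lesssim r^{(\beta-3)/4}\|\psi\|_2, \tag{3.2}$$

$$\|\nabla F_r(v)-\nabla F_r(v')\|_2\lesssim r^{(\beta-2)/4}\|\psi\|_2\,\|v-v'\|_\infty. \tag{3.3}$$

*Proof.* Fix $z$. Put $M=16/\beta$ and $\rho_s=\varrho_{\ell_s,M}$, and write $(\rho_s\phi)(x)=\int\rho_s(x,y)\phi(y)\,dy$. Set

$$\Theta_r(x)=\sup_{v\in V}\big(|\nabla G_r(v)(x)|+|\nabla^2G_r(v)(x,x)|\big).$$

**Step 1: splitting off one or two Gaussian directions.** Let the index $i$ run over $\{1\}$ or over $\{1,2\}$. Choose points $x_i\in I$, unit vectors $\xi_i\in\mathbb R^d$, and $j\in\{0,1\}$. Let $\varphi^i\in V$ represent the functional $v\mapsto\xi_i\cdot\partial_x^jv(x_i)$ on $V$, and put $\varphi^i_s=P_s\varphi^i$.

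The eigenfunction expansion gives

$$\|\varphi_s^i\|_2^2\lesssim\ell_s^{-1-2j},\qquad Q\varphi^i_s(y)=\partial_x^jq_s(x_i,y)\,\xi_i .$$

We can therefore fix $c_0>0$, independent of $N$, such that $c(s)=c_0\ell_s^{1+2j}$ satisfies $c(s)\|\varphi^i_s\|_2^2\le\kappa/4$.

Let $U$ be the diffusion on $V$ started at $v$, with drift $\frac12\Delta U_s+\pi b_N(QU_s)$ and diffusion matrix

$$\pi a_N(QU_s)\pi-c(s)\sum_i\varphi^i_s\otimes\varphi^i_s\ \ge\ \kappa/2 .$$

Let the $\theta^i$ be centered continuous Gaussian martingales, independent of each other and of $U$, with variance

$$\nu(s)=\int_0^sc(s')\,ds'\asymp s\,\ell_s^{1+2j}.$$

For a deterministic vector $\eta$, write $\eta\cdot\varphi_s=\sum_i\eta_i\varphi^i_s$, and set

$$U^\eta_s=U_s+(\eta+\theta_s)\cdot\varphi_s .$$

This process has drift $\frac12\Delta U^\eta_s+\pi b_N(QU_s)$ and diffusion matrix $\pi a_N(QU_s)\pi$. Itô's formula for $G_{r-s}(U_s^\eta)$ gives, for $0<S\le r$,

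$$G_r(v+\eta\cdot\varphi_0)=\mathbb E\,G_{r-S}(U^\eta_S)+\int_0^S\mathbb E\,J_s(\eta+\theta_s)\,ds. \tag{3.4}$$

Here, with $\hat U=U_s+\eta\cdot\varphi_s$,

$$\begin{aligned}J_s(\eta)={}&\big\langle b_N(Q\hat U)-b_N(QU_s),\nabla G_{r-s}(\hat U)\big\rangle\\&+\tfrac12\int_I\big[a_N(Q\hat U(y))-a_N(QU_s(y))\big]:\nabla^2G_{r-s}(\hat U)(y,y)\,dy.\end{aligned}$$

For fixed $N$, the $\eta$-derivatives of $J_s$ of order at most two are bounded by $C_N(1+|\eta|)$. So we may differentiate (3.4) at $\eta=0$ under the integrals.

At time $s$, the integrand depends on $\eta$ and $\theta$ only through $\eta+\theta_s$. By Gaussian integration by parts, $\partial_{\eta_1}$ may therefore be replaced by multiplication by $\theta^1_s/\nu(s)$. Likewise, $\partial_{\eta_1}\partial_{\eta_2}$ may be replaced by multiplication by $\theta_s^1\theta_s^2/\nu(s)^2$.

Write $\theta_s=\nu(s)^{1/2}\zeta_s$, where $\zeta_s$ is a standard Gaussian vector. By (2.2) and $\ell_s\ge s^{1/2}$,

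$$|\theta^i_s\,Q\varphi^i_s(y)|\lesssim|\zeta_s|\,s^{1/4}(1+|x_i-y|/\ell_s)^{-M/\beta}.$$

Applying the modulus $\omega$, we obtain

$$|J_s(\theta_s)|\lesssim(1+|\zeta_s|)\,s^{\beta/4}\ell_s\sum_i(\rho_s\Theta_{r-s})(x_i), \tag{3.5}$$

$$|G_0(U^0_r)-G_0(U_r)|\lesssim(1+|\zeta_r|)\,r^{\beta/4}\ell_r\sum_i\rho_r(x_i,z). \tag{3.6}$$

**Step 2: first derivatives and the diagonal of the Hessian.** Take $S=r$. In the terminal term we may subtract $G_0(U_r)$, because the Gaussian weights are centered and independent of $U$.

With one direction, (3.4)–(3.6) give

$$|\partial_x^j\nabla G_r(v)(x)|\lesssim r^{\frac\beta4-\frac12}\ell_r^{\frac12-j}\rho_r(x,z)+\int_0^rs^{\frac\beta4-\frac12}\ell_s^{\frac12-j}(\rho_s\Theta_{r-s})(x)\,ds. \tag{3.7}$$

Next take two directions, with $j=0$ and $x_1=x_2=x$. The Gaussian weight now has size $(s\ell_s)^{-1}$. Adding the resulting bound to (3.7) with $j=0$ gives

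$$\Theta_r(x)\lesssim r^{\beta/4-1}\rho_r(x,z)+\int_0^rs^{\beta/4-1}(\rho_s\Theta_{r-s})(x)\,ds .$$

The function $\vartheta(r)=\sup_x\Theta_r(x)/\rho_r(x,z)$ is bounded on $[0,1]$ for fixed $N$. Since $\ell_s\vee\ell_{r-s}\asymp\ell_r$, estimate (2.1) yields

$$\vartheta(r)\lesssim r^{\beta/4-1}+\int_0^rs^{\beta/4-1}\vartheta(r-s)\,ds .$$

The $n$-fold convolution of $s^{\beta/4-1}$ is $\Gamma(\beta/4)^ns^{n\beta/4-1}/\Gamma(n\beta/4)$. Iterating the inequality therefore gives $\vartheta(r)\lesssim r^{\beta/4-1}$, uniformly in $N$. That is,

$$\Theta_r(x)\lesssim r^{\beta/4-1}\rho_r(x,z). \tag{3.8}$$

Insert (3.8) into (3.7). Use $\ell_s\le\ell_r$ when $j=0$, and $\ell_s\ge s^{1/2}$ when $j=1$. We get

$$|\nabla G_r(v)(x)|\lesssim r^{\beta/4-1/2}\ell_r^{1/2}\rho_r(x,z),\qquad|\partial_x\nabla G_r(v)(x)|\lesssim r^{(\beta-3)/4}\rho_r(x,z). \tag{3.9}$$

The kernel $\rho_r$ defines a uniformly bounded operator on $L^1$ and on $L^2$. Also $\|\Lambda\varphi\|_2=\|\partial_x\varphi\|_2$ for $\varphi\in V$, and $\ell_r\asymp\sqrt r$ for $r\ge N^{-2}$. Hence (3.8) and (3.9) imply (3.1) and (3.2).

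**Step 3: the Hessian off the diagonal.** Let $r\ge N^{-2}$ and $S\le r/2$. Use two directions with $j=0$. In the terminal term of (3.4), integrate by parts in $\theta^1$ only. That term becomes

$$\mathbb E\Big[\frac{\theta^1_S}{\nu(S)}\ \xi_2\cdot\big(P_S\nabla G_{r-S}(U^0_S)\big)(x_2)\Big].$$

Estimate it using (3.9), (2.1), (2.2) and $\nu(S)\gtrsim S^{3/2}$. Estimate the integral term using (3.5) and (3.8). The result is

$$|\nabla^2G_r(v)(x_1,x_2)|\lesssim S^{-3/4}r^{(\beta-1)/4}\rho_r(x_2,z)+S^{\beta/4}r^{\beta/4-3/2}.$$

Put $\epsilon_i=(1+|x_i-z|/\ell_r)^{-M}$ and choose $S=r\epsilon_2/2$. The right side is then $\lesssim r^{\beta/4-3/2}\epsilon_2^{\beta/4}$.

By symmetry of the Hessian, the same bound holds with $\epsilon_1$ in place of $\epsilon_2$. Take the geometric mean of the two bounds. Since $M\beta/8=2$,

$$|\nabla^2G^z_r(v)(x_1,x_2)|\lesssim r^{(\beta-2)/4}\,\varrho_{\ell_r,2}(x_1,z)\,\varrho_{\ell_r,2}(x_2,z).$$

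Integrating along the segment from $v'$ to $v$, we find

$$|\nabla F_r(v)(x)-\nabla F_r(v')(x)|\lesssim r^{(\beta-2)/4}\|v-v'\|_\infty\int\varrho_{\ell_r,2}(x,z)|\psi(z)|\,dz .$$

The projection $\pi$ drops out here because the rows of $\nabla^2G(x,\cdot)$ lie in $V$. Taking the $L^2$ norm in $x$ proves (3.3). ∎

## 4. The stability estimate

Work on a filtered probability space that satisfies the usual conditions and carries a cylindrical Brownian motion $B$. A *controlled solution* is a triple $(u,\alpha,g)$ such that

$$du=\big(\tfrac12\Delta u+b(u)+g\big)\,dt+R[\alpha]^*\,dB,$$

where:

- $u$ is a continuous adapted $E$-valued process, with $u_0$ possibly random;
- $\alpha$ is a progressively measurable process of elliptic fields;
- $g$ is progressively measurable, with paths in $L^2_{\rm loc}(\mathbb R_+;H)$.

Let $(u,\alpha,g)$ and $(u',\alpha',g')$ be controlled solutions driven by the same $B$. Put $w=u-u'$ and

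$$Z_t=w_t-P_tw_0-\int_0^tP_{t-s}(g_s-g'_s)\,ds,\qquad\varepsilon_t=\|\alpha_t-a(u_t)\|_\infty+\|\alpha'_t-a(u'_t)\|_\infty .$$

Let $\tau$ be a stopping time, and put $\chi_t=\mathbf 1_{\{t<\tau\}}$. Fix $p\ge100/\beta$, and write $[\![\,\cdot\,]\!]$ for the $L^p(\Omega)$ norm. Define

$$\mathcal G(g)=\Big[\!\!\Big[\Big(\int_0^T\chi_s\|g_s\|_2^2\,ds\Big)^{1/2}\Big]\!\!\Big],\qquad\delta=[\![\chi_0\|w_0\|_\infty]\!]+\sup_{t\le T}[\![\chi_t\varepsilon_t]\!]+\mathcal G(g)+\mathcal G(g').$$

**Proposition 3.**

(i) For every $T>0$,

$$\big[\!\big[\sup_{t\le T}\chi_t\|w_t\|_\infty\big]\!\big]\le C(p,T,d,\beta,\kappa,L)\,\delta .$$

(ii) There is $T_0=T_0(p,d,\beta,\kappa,L)\in(0,1]$ such that, for $T\le T_0$,

$$\big[\!\big[\sup_{t\le T}\chi_t\|Z_t\|_\infty\big]\!\big]\lesssim T^{\beta/32}\delta .$$

If $g'$ is deterministic, (ii) also holds with $\mathcal G(g')$ replaced by $T\sup_{s\le T}\|g'_s\|_\infty$ in the definition of $\delta$.

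*Proof.* First let $T\le1$. By continuity of paths, we may assume $\tau\le T$. By stopping when $\|w_t\|_\infty$ reaches $n$, and letting $n\to\infty$ at the end, we may also assume that $\chi_t\|w_t\|_\infty$ is bounded.

Write $R_t=R[\alpha_t]$ and $R_t'=R[\alpha'_t]$. Define a random seminorm on $H$, and its size on $V_k$, by

$$\mathcal N_t(\varphi)=\chi_t\Big(\|(R_t-R'_t)\varphi\|_2+|\langle b(u_t)-b(u'_t),\varphi\rangle|\Big),\qquad D_k(t)=\sup_{\varphi\in V_k,\ \|\varphi\|_2\le1}\mathcal N_t(\varphi).$$

Put $\gamma=\frac12-\frac\beta4$ and

$$X=\big[\!\big[\sup_{t\le T}\chi_t\|w_t\|_\infty\big]\!\big],\qquad Y=\sup_{0<t\le T}\ \sup_{k\ge t^{-1/2}}k^{-\gamma}[\![D_k(t)]\!].$$

Both quantities are finite. We will bound each in terms of the other.

We use the following consequence of the definition of $Y$. Let $K\ge s^{-1/2}$ and $A$ be deterministic. If a possibly random $\varphi$ satisfies $\|\varphi\|_2\le A$ and $\|\Lambda\varphi\|_2\le KA$, then

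$$[\![\mathcal N_s(\varphi)]\!]\lesssim YK^\gamma A. \tag{4.1}$$

Indeed, a dyadic decomposition in frequency gives $\mathcal N_s(\varphi)\le A\sum_{j\ge0}2^{1-j}D_{2^jK}(s)$, and $\gamma<1$.

**Step 1: bounding $X$ by $Y$.** For a unit vector $\xi\in\mathbb R^d$ and $(t,x)\in[0,1]\times I$, put $\varphi^{t,x}_s=\mathbf 1_{\{s<t\}}\,p_{t-s}(x,\cdot)\xi$ and

$$\bar Z(t,x)=\int_0^1\chi_s\langle b(u_s)-b(u_s'),\varphi_s^{t,x}\rangle\,ds+\int_0^1\chi_s\langle(R_s-R'_s)\varphi^{t,x}_s,dB_s\rangle .$$

By the mild formulation and the local property of stochastic integrals, $\bar Z(t,x)=\xi\cdot Z_t(x)$ on $\{t<\tau\}$.

Let $\varphi_s=\varphi_s^{t,x}-\varphi_s^{t',x'}$ and $\mu_s=|t-s|\wedge|t'-s|$. The standard heat kernel estimates are

$$\|\varphi_s\|_2^2\lesssim\mu_s^{-1/2},\qquad\|\Lambda\varphi_s\|_2^2\lesssim\mu_s^{-3/2},\qquad\int_0^1\|\varphi_s\|_2^2\,ds\lesssim|t-t'|^{1/2}+|x-x'| .$$

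When $\varphi_s\neq0$, apply (4.1) with $A=\|\varphi_s\|_2$ and $K=s^{-1/2}\vee(\|\Lambda\varphi_s\|_2/A)$. With $c=\beta/4$, this gives

$$\begin{aligned}[\![\mathcal N_s(\varphi_s)]\!]^2&\lesssim Y^2\big(s^{-\gamma}\|\varphi_s\|_2^2+\|\varphi_s\|_2^{2-2\gamma}\|\Lambda\varphi_s\|_2^{2\gamma}\big)\\&\lesssim Y^2\|\varphi_s\|_2^{2c}\,(s^{-\gamma}+\mu_s^{-\gamma})\,\mu_s^{-(1-c)/2}.\end{aligned}$$

Since $\gamma':=\gamma/(1-c)<1/2$, the integral $\int_0^1(s^{-\gamma'}+\mu_s^{-\gamma'})\mu_s^{-1/2}ds$ is bounded uniformly in $t,t'$. The Burkholder–Davis–Gundy (BDG), Minkowski and Hölder inequalities now give

$$[\![\bar Z(t,x)-\bar Z(t',x')]\!]\lesssim Y\Big(\int_0^1\|\varphi_s\|_2^2\,ds\Big)^{c/2}\lesssim Y\big(|t-t'|+|x-x'|\big)^{\beta/16}.$$

We have $\beta/16-2/p>\beta/32$. By Kolmogorov's criterion, the $\beta/32$-Hölder seminorm of $\bar Z$ has $L^p$ norm $\lesssim Y$. Since $\bar Z(0,\cdot)=0$,

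$$\big[\!\big[\sup_{t\le T}\chi_t\|Z_t\|_\infty\big]\!\big]\lesssim T^{\beta/32}Y. \tag{4.2}$$

The quantity $\|\int_0^tP_{t-s}g_s\,ds\|_\infty$ is bounded both by $C(\int_0^t\|g_s\|_2^2ds)^{1/2}$ and by $T\sup_{s\le T}\|g_s\|_\infty$. The same holds for $g'$. So, for either definition of $\delta$,

$$X\lesssim\delta+T^{\beta/32}Y. \tag{4.3}$$

**Step 2: spatial averages of the coefficients.** Let $f$ be an entry of $a$ or of $b$. Let $0<t\le T$ and $k\ge t^{-1/2}$, and let $\psi$ satisfy (2.3). We claim that

$$\big[\!\big[\chi_t\langle\psi,f(u_t)-f(u'_t)\rangle\big]\!\big]\lesssim k^{(1-\beta)/2}(X+\delta)+k^{\gamma-\beta/2}Y. \tag{4.4}$$

Put $h=k^{-2}/2$, so that $h\le t/2$. Take $N$ with $N^{-2}<h$, and let $F$ be as in Section 3. Write $r=t-s$. Itô's formula for the finite-dimensional semimartingale $\pi u$ gives

$$\begin{aligned}F_0(u_t)={}&F_h(u_{t-h})+\int_{t-h}^t\langle R_s\nabla F_r(u_s),dB_s\rangle\\&+\int_{t-h}^t\big\langle\nabla F_r(u_s),\,g_s+b(u_s)-b_N(Qu_s)\big\rangle\,ds\\&+\frac12\int_{t-h}^t\!\int_I\big[\alpha_s(y)-a_N(Qu_s(y))\big]:\nabla^2F_r(u_s)(y,y)\,dy\,ds .\end{aligned}$$

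As $N\to\infty$, almost surely $F_0(u_t)\to\langle\psi,f(u_t)\rangle$. Also $a_N(Qu)\to a(u)$ and $b_N(Qu)\to b(u)$ uniformly on $[0,t]\times I$. By (3.1), the following changes therefore produce errors that tend to $0$ in probability:

- replacing $F_0(u_t)$, $a_N(Qu_s)$ and $b_N(Qu_s)$ by their limits;
- restricting the stochastic integral and the integral containing $g$ to $r\ge N^{-2}$.

Make these changes, subtract the same identity for $u'$, and multiply by $\chi_t$. On $\{\chi_t=1\}$ we may insert $\chi_s$ into every integral. We now bound the four remaining terms in $L^p(\Omega)$, uniformly in $N$.

*Initial term.* By (3.2) with $q=1$, it is $\lesssim h^{(\beta-1)/4}X\lesssim k^{(1-\beta)/2}X$.

*Terms containing $\alpha-a(u)$ and $\alpha'-a(u')$.* By (3.1), they are $\lesssim\delta\int_0^hr^{\beta/4-1}dr\lesssim\delta$.

*Terms containing $g$ and $g'$.* By (3.2) with $q=2$ and Cauchy–Schwarz, they are

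$$\lesssim k^{1/2}h^{(\beta+1)/4}\big(\mathcal G(g)+\mathcal G(g')\big)\lesssim\delta .$$

For the alternative definition of $\delta$, use $q=1$ for the term containing $g'$. It is then $\lesssim h^{(\beta+3)/4}\sup_s\|g'_s\|_\infty\lesssim k^{(1-\beta)/2}\delta$, because $h\le T$.

*Stochastic integral.* Its integrand is

$$\chi_sR_s\big(\nabla F_r(u_s)-\nabla F_r(u'_s)\big)+\chi_s(R_s-R'_s)\nabla F_r(u'_s).$$

By (3.3), the first summand has $L^p(\Omega;H)$ norm $\lesssim k^{1/2}r^{(\beta-2)/4}X$.

For the second summand, note that $s\ge t/2\ge r$. By (3.2), we may apply (4.1) with $K=r^{-1/2}$ and $A=Ck^{1/2}r^{(\beta-1)/4}$. Its norm is therefore $\lesssim k^{1/2}r^{(\beta-1)/4-\gamma/2}Y$.

By BDG and Minkowski, the stochastic integral has norm at most a constant times

$$k^{1/2}X\Big(\int_0^hr^{\beta/2-1}dr\Big)^{1/2}+k^{1/2}Y\Big(\int_0^hr^{3\beta/4-1}dr\Big)^{1/2}\lesssim k^{(1-\beta)/2}X+k^{\gamma-\beta/2}Y .$$

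Fatou's lemma along a subsequence $N\to\infty$ now proves (4.4).

**Step 3: closing the estimates.** By Lemma 1 and the identity $\pi_k=\pi_kQ_k$,

$$D_k(t)\lesssim\chi_t\log(2k)\Big(\varepsilon_t+\|\Pi_k(a(u_t)-a(u'_t))\|_\infty+\|Q_k(b(u_t)-b(u'_t))\|_\infty\Big).$$

Apply (2.4) and Fubini's theorem. Then apply (4.4) to each row $\psi$ of the kernels of $\Pi_k$ and $Q_k$. Since $k^{1/p}\log(2k)\lesssim k^{\beta/4}$, we get

$$[\![D_k(t)]\!]\lesssim k^\gamma\big(X+\delta+k^{-\beta/4}Y\big),\qquad k\ge t^{-1/2}.$$

Here $k\ge T^{-1/2}$, so $Y\lesssim X+\delta+T^{\beta/8}Y$. Combining this with (4.3) gives

$$Y\lesssim\delta+T^{\beta/32}Y .$$

Since $Y$ is finite, $Y\lesssim\delta$ for all $T\le T_0$, if $T_0$ is small enough. Now (4.2) gives (ii), and (4.3) gives (i) for $T\le T_0$.

For general $T$, apply this bound successively to the processes restarted at the times $jT_0$, with stopping times $(\tau-jT_0)^+$. At each step, the initial term is controlled by the previous step. ∎

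## 5. Proofs of the theorems

### Proof of Theorem B

Write $[s]=\lfloor ns\rfloor/n$. Define $u^n$ recursively, one time step at a time, by

$$u^n_t=P_tu_0+\int_0^tP_{t-s}\,b(u^n_{[s]})\,ds+\int_0^tP_{t-s}\,R[a(u^n_{[s]})]^*\,dB_s .$$

Since $\|R\|\le\kappa^{-1/2}$, BDG and Kolmogorov's criterion bound all moments of a space-time Hölder norm of the stochastic convolution, uniformly in $n$. Since $b$ has linear growth, Gronwall's lemma then bounds all moments of $\|u^n\|_T$. The drift integral is therefore Hölder continuous as well, with uniformly bounded moments. Finally, $t\mapsto P_tu_0$ is continuous in $E$. Hence

$$\sup_{t\le T}\|u^n_t-u^n_{[t]}\|_\infty\to0\quad\text{in every }L^p(\Omega),\ p<\infty. \tag{5.1}$$

The process $u^n$ is a controlled solution, with $\alpha_t=a(u^n_{[t]})$ and $g_t=b(u^n_{[t]})-b(u^n_t)$. By (5.1) and Proposition 3(i) with $\tau=\infty$, the sequence $(u^n)$ is Cauchy in $L^p(\Omega;C([0,T];E))$. Its limit is adapted to the completed filtration of $B$. The limit solves (1.2), because $\alpha\mapsto R[\alpha]e_i$ is continuous for each $i$ by Lemma 1.

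Now let $u$ be any solution of (1.2) started at $u_0$, on any filtered space. Then $(u,a(u),0)$ is a controlled solution, and Proposition 3(i) shows that $u^n\to u$. This proves pathwise uniqueness. It also proves uniqueness in law, because the law of $u^n$ does not depend on the probability space.

Finally, $\tilde u$ is a controlled solution for $(a,b)$, with $\alpha=\tilde a(\tilde u)$ and $g=(\tilde b-b)(\tilde u)$. Proposition 3(i) gives the stated bound for $p\ge100/\beta$. Jensen's inequality gives it for smaller $p$. ∎

### Proof of Theorem A

Existence and uniqueness in law follow from Theorem B and the equivalence of (1.1) and (1.2).

For the inequality, we may assume that $\operatorname{Ent}(\nu|\mu)<\infty$. We may further assume that $\phi=d\nu/d\mu$ is bounded above and away from zero. Indeed, the normalized truncations of $\phi$ to $[1/n,n]$ converge to $\phi$ in $L^1(\mu)$, their entropies converge, and $W_2$ is weakly lower semicontinuous.

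Let $u$ solve (1.2) in the augmented filtration of $B$, and put $d\mathbb Q=\phi(u)\,d\mathbb P$. By martingale representation and Girsanov's theorem, there is a predictable $H$-valued process $h$ such that $\tilde B=B-\int_0^\cdot h_s\,ds$ is a cylindrical Brownian motion under $\mathbb Q$, and

$$\operatorname{Ent}(\nu|\mu)=\tfrac12\,\mathbb E^{\mathbb Q}\int_0^T\|h_s\|_2^2\,ds .$$

Under $\mathbb Q$, the process $u$ has law $\nu$. It is a controlled solution driven by $\tilde B$, with $\alpha=a(u)$ and $g=R[a(u)]^*h$. Let $u'$ solve (1.2) from $u_0$ with noise $\tilde B$. Then $u'$ has law $\mu$ under $\mathbb Q$.

Put $A_t=(\int_0^t\|g_s\|_2^2ds)^{1/2}$ and $p=100/\beta$. For $\lambda>0$, apply Proposition 3(i) with $\tau=\inf\{t:A_t\ge\lambda\}$. In this case $\delta=[\![A_T\wedge\lambda]\!]$. Markov's inequality gives

$$\mathbb Q\big(\|u-u'\|_T>\lambda\big)\le\mathbb Q(A_T\ge\lambda)+C\lambda^{-p}\,\mathbb E^{\mathbb Q}(A_T\wedge\lambda)^p .$$

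Multiply by $2\lambda$ and integrate over $\lambda>0$. Since $\int_0^\infty2\lambda^{1-p}(A\wedge\lambda)^pd\lambda=\frac p{p-2}A^2$, we obtain

$$W_2(\nu,\mu)^2\le\mathbb E^{\mathbb Q}\|u-u'\|_T^2\le C'\,\mathbb E^{\mathbb Q}A_T^2\le\frac{2C'}\kappa\operatorname{Ent}(\nu|\mu).\qquad∎$$

### Proof of Theorem C

The solution is a Markov process. To see this, approximate $u_t$ in $L^p(\Omega;E)$ by simple $\mathcal F_t$-measurable random variables, restart the equation from them, and apply Proposition 3(i). Thus $(\mathcal P_t)$ is a semigroup.

**Step 1: halving the distance.** We claim that there is $h_0\in(0,1]$ with the following property. For $0<h\le h_0$ and $v,v'\in E$, there is a pair $(U,U')$ such that $U$ has law $\mathcal P_h(v,\cdot)$ and

$$\mathbb E\|U-U'\|_\infty^2\le\tfrac14\|v-v'\|_\infty^2,\qquad\operatorname{Ent}\big(\operatorname{Law}(U')\,\big|\,\mathcal P_h(v',\cdot)\big)\le\frac{\|v-v'\|_\infty^2}{2\kappa h}. \tag{5.2}$$

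Let $u'$ solve (1.2) from $v'$ with noise $B'$ under $\mathbb P$. For $s\le h$, put

$$g'_s=h^{-1}P_s(v-v'),\qquad B=B'-\int_0^\cdot\big(R[a(u'_s)]^*\big)^{-1}g'_s\,ds .$$

The integrand has $H$-norm at most $\kappa^{-1/2}h^{-1}\|v-v'\|_\infty$. By Girsanov's theorem, $B$ is a cylindrical Brownian motion on $[0,h]$ under a measure $\mathbb Q$ with

$$\operatorname{Ent}(\mathbb Q|\mathbb P)\le\frac{\|v-v'\|_\infty^2}{2\kappa h}.$$

Under $\mathbb Q$, the triple $(u',a(u'),g')$ is a controlled solution driven by $B$. Let $u$ solve (1.2) from $v$ with noise $B$. The choice of $g'$ gives $u_h-u'_h=Z_h$.

Apply Proposition 3(ii) with $T=h$, $\tau=\infty$ and the alternative definition of $\delta$, so that $\delta\le2\|v-v'\|_\infty$. It yields

$$[\![\,\|u_h-u_h'\|_\infty]\!]\lesssim h^{\beta/32}\|v-v'\|_\infty .$$

If $h_0$ is small enough, $(U,U')=(u_h,u'_h)$ therefore satisfies (5.2) under $\mathbb Q$.

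**Step 2: iteration.** Fix a bounded Lipschitz function $\Phi:E\to\mathbb R$ and $\eta>0$. Call a pair $(t,c)$ *admissible* if

$$\mathcal P_t\Phi(v)\le\log\mathcal P_te^\Phi(v')+c\|v-v'\|_\infty^2+\eta\qquad\text{for all }v,v'\in E .$$

The pair $(0,c_*)$ is admissible for $c_*=\operatorname{Lip}(\Phi)^2/(4\eta)$.

Suppose $(t,c)$ is admissible and $0<h\le h_0$. Evaluate the inequality at $(U,U')$ and take expectations. Then use (5.2) and the entropy inequality $\int\Psi\,d\nu\le\log\int e^\Psi d\mu+\operatorname{Ent}(\nu|\mu)$, with $\Psi=\log\mathcal P_te^\Phi$. This shows that

$$\Big(t+h,\ \frac c4+\frac1{2\kappa h}\Big)\quad\text{is admissible.}$$

Given $0<t\le h_0$, put $t_j=2^{-j}t/(1-2^{-n})$ for $1\le j\le n$. These numbers sum to $t$. Starting from $(0,c_*)$, take steps of lengths $t_n,t_{n-1},\dots,t_1$, in this order. We find that $(t,c)$ is admissible with

$$c=4^{-n}c_*+\sum_{j=1}^n\frac{4^{1-j}}{2\kappa t_j}\le4^{-n}c_*+\frac2{\kappa t}.$$

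Letting $n\to\infty$ and then $\eta\to0$ gives the log-Harnack inequality

$$\mathcal P_t\Phi(v)\le\log\mathcal P_te^\Phi(v')+\frac{2\|v-v'\|_\infty^2}{\kappa t}.$$

Take the supremum over bounded Lipschitz $\Phi$. The Donsker–Varadhan formula gives the entropy bound for $t\le h_0$. The bound extends to larger $t$ because a Markov kernel does not increase relative entropy.

By Pinsker's inequality, $v\mapsto\mathcal P_t(v,\cdot)$ is Lipschitz in total variation, so $\mathcal P_t$ is strong Feller. Finiteness of the entropies shows that, for fixed $t>0$, the measures $\mathcal P_t(v,\cdot)$ are mutually equivalent. By Doob's theorem, there is at most one invariant probability measure. ∎
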